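\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,enumerate,geometry}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\A}{\mathbb A}\newcommand{\B}{\mathbb B}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\bt}{\mathrm{bot}}\newcommand{\tp}{\mathrm{top}}
\newcommand{\lkt}{\widetilde{\operatorname{lk}}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\cl}{cl}\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
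\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{A $p$-adic Class Number Formula for Asai $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F67; 11F70; 11F75; 11R23}

\begin{abstract}
Let $\Pi$ be a conjugate self-dual cohomological cuspidal representation of
$\GL_n$ over a CM field, ordinary at $p$. One of its Asai $L$-functions has a
pole at $s=1$, a point outside the interpolation range of the associated
$p$-adic $L$-function. We compute the residue of the $p$-adic $L$-function at
this point. It is the algebraic part of the complex residue times a $p$-adic
regulator, which measures the derived diamond action from the lowest to the
highest degree of cuspidal cohomology. Consequently the $p$-adic $L$-function has
a pole if and only if Hida's eigenvariety is smooth at $\Pi$, of the dimension
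predicted by the non-abelian Leopoldt conjecture. This extends Colmez's residue
formula for totally real fields from $\GL_1$ to $\GL_n$. The proof writes the
$p$-adic $L$-function as a linking number and compares translations of a
$p$-adic ball with its de Rham complex.
\end{abstract}
\maketitle
\tableofcontents

\section{Notations and preliminaries}\label{s:not}
The following conventions are in force everywhere.
\begin{itemize}
\item $E$ is a CM field with maximal totally real subfield $F$. We put
$d=[F:\Q]$, fix $n\ge2$, and set $r=nd$ and $b=d\binom n2$. A CM type $\Sigma$ is
fixed and identified with the set of real places of $F$. We write $\sgn_{E/F}$
for the quadratic Hecke character and $\varepsilon=\sgn_{E/F}^{\,n-1}$.

\item $p$ is any prime, and an isomorphism $\Qbar_p\simeq\C$ is fixed. $L$ is a
sufficiently large finite extension of $\Q_p$, with integers $O_L$. On $p$-adic
numbers, $\log$ is Iwasawa's logarithm, and $\langle x\rangle^s=\exp(s\log x)$.

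\item $G=\Res_{E/\Q}\GL_n$ and $H=\Res_{F/\Q}\GL_n$. The subgroups $\bar B$, $T$,
$N$ are lower triangular, diagonal, and upper unipotent. $V=F^n$ consists of rows,
$e_n=(0,\dots,0,1)$, and $R$ denotes right translation. The superscript $+$ means
totally positive determinant, and $\R_+\subset H(\R)$ is the group of positive
scalars, embedded diagonally.

\item $\psi$ is the character of $F\backslash\A_F$ equal to $e^{2\pi\mathrm ix}$
at each real place. We fix $\vartheta\in E^\times$ with $\bar\vartheta=-\vartheta$
and form Whittaker models with $\psi_E(x+\vartheta y)=\psi(y)$. The field $F_v$
has its self-dual measure and $E_v=F_v\oplus\vartheta F_v$ the product measure. A
Haar measure on $H(\A)$ is fixed, with $\vol\GL_n(O_{F_v})=1$ for finite $v$.

\item $\lambda=(\lambda_\sigma,\lambda_{\bar\sigma})_{\sigma\in\Sigma}$ is a
dominant weight of $G$ with $\lambda_{\bar\sigma,i}=-\lambda_{\sigma,n+1-i}$. A
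function $P$ has \emph{weight} $\lambda$ if $P(\bar bg)=\lambda(\bar b)P(g)$ for
$\bar b\in\bar B$. The regular functions of weight $\lambda$ on $G$ form the
irreducible representation $\mathcal V_\lambda$, and $M=\mathcal V_\lambda^\vee$. Put
\[
b_{\sigma,ij}=\lambda_{\sigma,i}-\lambda_{\sigma,j}+j-i,\qquad
t_0=\min_{\sigma,i}(\lambda_{\sigma,i}-\lambda_{\sigma,i+1}).
\]

\item $I(\chi)$ is the principal series obtained by normalized induction from
$\bar B$. Tate's factor $\gamma(0,\theta,\psi)$ is written $\gamma(\theta,\psi)$.

\item A finite order character $\eta$ of $\Z_p^\times$ is also viewed as the Hecke
character of $F$ with value $\eta(\Nm\mathfrak q)$ at a uniformizer of
$\mathfrak q\nmid p$. It equals $\eta\circ\Nm^{-1}$ on $O_{F,p}^\times$.

\item A constant is \emph{universal} if it is nonzero and independent of $\Pi$,
$\lambda$, $p$ and the test data. All signs written $\pm$ are universal.
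\end{itemize}

\section{Introduction}

The analytic class number formula has a $p$-adic counterpart. For a totally real
field $F$, Colmez \cite{Col} proved that
\begin{equation}\label{colmez}
\frac{\Res_{s=1}\zeta_{F,p}(s)}{R_p}=\frac{\Res_{s=1}\zeta_F^{(p)}(s)}{R_\infty},
\end{equation}
where $R_p$ and $R_\infty$ are the two regulators of the units and $\zeta_F^{(p)}$
lacks the Euler factors above $p$. Hence $\zeta_{F,p}$ has a pole exactly when
Leopoldt's conjecture holds for $F$. The point $s=1$ is not an interpolation
point, so \eqref{colmez} is not visible from the definition of $\zeta_{F,p}$.

The zeta function of $F$ is the Asai $L$-function of the trivial representation of
$\GL_1(\A_E)$. Now let $\Pi$ be a cuspidal representation of $\GL_n(\A_E)$ which is
conjugate self-dual and cohomological with coefficients in $M$. Then
$L(s,\Pi,\As\otimes\varepsilon)$, where $\As=\As^+$, has a simple pole at $s=1$. If
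$\Pi$ is a base change from a unitary group, this is the adjoint $L$-function of
that group twisted by $\sgn_{E/F}$. Leopoldt's conjecture also has an analogue for
$\Pi$, namely Hida's conjecture on the dimension of the ordinary Hecke algebra
\cite{Hid98,KT}. Our purpose is to prove the analogue of \eqref{colmez} for $\Pi$,
and to connect it with Hida's conjecture.

We recall what is known about the ingredients. Grobner--Harris--Lapid \cite{GHL}
related the complex residue to a period in the highest degree of cuspidal
cohomology, following work of Hida \cite{Hid99} for $n=2$. Wang \cite{Wan} has
interpolated these residues along Hida families, for $F=\Q$ and $n$ odd. He notes
that his method does not reach the cyclotomic variable. For $n=2$, cyclotomic
$p$-adic Asai $L$-functions were constructed by Loeffler--Williams \cite{LW} and
Balasubramanyam--Ghate--Vangala \cite{BGV} when $F=\Q$, and by Namikawa \cite{Nam}
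in general. They use the lowest degree, and their functions may have poles.
Operators on $p$-adic cohomology which raise the degree were studied by
Hansen--Thorne \cite{HT} and Khare--Ronchetti \cite{KR}, in connection with
Venkatesh's conjectures. At the archimedean places, Lin and She \cite{LS} recently
evaluated the Flicker integral on the minimal $U(n)$-type, for both parities. We
need one parity for the lowest degree and the other for the highest.

We assume that $\Pi$ is \emph{ordinary} at $p$. This means that $\Pi_p$ is a quotient
of $I(\chi)$ for a character $\chi$ of $T(\Q_p)$ such that
$\chi\delta_{\bar B}^{1/2}\lambda$ takes values in $p$-adic units. The prime $p$ may
be split, inert or ramified in $E/F$, and $\Pi_p$ may be ramified. Put
\begin{gather}
\mathcal E_\infty(s)=\prod_{\sigma\in\Sigma}\prod_{i<j}
 \frac{\Gamma(s+b_{\sigma,ij})}{(2\pi\mathrm i)^{s+b_{\sigma,ij}}},\notag\\
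\mathcal L(s,\eta)=\mathcal E_\infty(s)
 \prod_{v\mid p}\gamma^+(\varepsilon_v\eta_v|\cdot|^s,\chi_v)^{-1}\cdot
 L^{(p)}(s,\Pi,\As\otimes\varepsilon\eta).\label{modL}
\end{gather}
Here $L^{(p)}$ is the Euler product over the finite places not above $p$, and
$\gamma^+$ is the product of Tate factors \eqref{gplus}. These are the modified
factors prescribed by Coates and Perrin-Riou \cite{Coa}, up to constants.

The cohomology of $\Pi$ lies in the degrees $b,\dots,b+r-1$, with multiplicity one at
both ends. Dividing the Whittaker classes in these two degrees by Betti--Whittaker
periods $\Omega^\bt$ and $\Omega^\tp$ gives algebraic classes $[W]^\bt$ and $[W]^\tp$
(Section~\ref{ss:periods}). The function whose residue we compute is the following
one. We construct it here because the residue is read off from the construction.

\begin{prop}\label{exist}
There is a unique meromorphic function $\mathcal L_p(\kappa)$ of the continuous
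characters $\kappa$ of $\Z_p^\times$ with the following properties. For each prime
$\mathfrak q\nmid p$ of $F$, of norm $q$, the product
$(1-q^n\kappa(q)^n)\mathcal L_p(\kappa)$ is a bounded measure. For $\eta$ of finite
order and $0\le t\le t_0$,
\[
\mathcal L_p(\eta x^t)=
\begin{cases}
\mathcal L(-t,\eta)/\Omega^\bt\in\Qbar,&\eta(-1)(-1)^t=-1,\\
0,&\text{otherwise}.
\end{cases}
\]
\end{prop}

Put $L_p(s)=\mathcal L_p(x^{-1}\langle x\rangle^{1-s})$. An infinitesimal change of
weight $\ell\in\Hom_{\rm cts}(T(\Z_p),L)$ gives a Bockstein operator $\partial_\ell$
of degree one on ordinary cohomology (Section~\ref{s:ord}). Enumerate the
homomorphisms $t\mapsto\log\sigma(t_i)$, for $\sigma\in\Sigma$ and $1\le i\le n$, as
$\ell_1,\dots,\ell_r$. The \emph{$p$-adic regulator} of $\Pi$ is defined by
\begin{equation}\label{reg}
\partial_{\ell_1}\cdots\partial_{\ell_{r-1}}[W]^\bt=R_p(\Pi)\,[W]^\tp
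\qquad(W\text{ ordinary at }p).
\end{equation}
For $n=1$ this recipe gives Leopoldt's regulator. The main result is as follows.

\begin{thm}\label{main}
The number $\Res_{s=1}\mathcal L(s,1)/\Omega^\tp$ is algebraic and nonzero, and
\[
\lim_{s\to1}(s-1)L_p(s)=R_p(\Pi)\cdot\frac{\Res_{s=1}\mathcal L(s,1)}{\Omega^\tp}.
\]
\end{thm}

With $R_\infty(\Pi)=\Omega^\tp/\Omega^\bt$, this is \eqref{colmez} with
$\mathcal L(s,1)/\Omega^\bt$ in place of $\zeta_F^{(p)}$. The two periods depend on
archimedean generators. These are normalized once, in weight zero, independently of
$\Pi$ and $p$.

Let $\mathbb T_\Pi$ be the completed local ring at $\Pi$ of the ordinary eigenvariety
of $G$, whose tame level is the conductor of $\Pi$ (Section~\ref{ss:leo}). Hida's
non-abelian Leopoldt conjecture predicts that $\dim\mathbb T_\Pi=nd+1$.

\begin{thm}\label{leo}
The following are equivalent:
\begin{enumerate}[\rm(a)]
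\item $L_p(s)$ has a pole at $s=1$;
\item $R_p(\Pi)\ne0$;
\item $\mathbb T_\Pi$ is regular of dimension $nd+1$.
\end{enumerate}
\end{thm}

We do not prove that these conditions hold; they imply Leopoldt's conjecture for
$F$ (Remark~\ref{rem:leo}). Venkatesh's conjectures \cite{PV,HT} suggest that
$R_\infty(\Pi)$ and $R_p(\Pi)$ are the complex and $p$-adic regulators of one motivic
cohomology group. Theorem~\ref{main} would then have the shape of Perrin-Riou's
$p$-adic Beilinson conjecture \cite{PR}. We neither prove nor use this interpretation.

The difficulty is that the two sides of Theorem~\ref{main} come from different
degrees. The $p$-adic $L$-function pairs $[W]^\bt$ with an Eisenstein class of degree
$r-1$, whereas the complex residue is a period of $[W]^\tp$. So the polar part of the
Eisenstein class must be identified with an $(r-1)$-fold cup product of logarithms.
We define the Eisenstein class as a linking number in a torus bundle, with
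coefficients in functions on a ball $\B\subset V\otimes\Q_p$. This is the homological
form of the topological polylogarithm \cite{Nor,BKL,BCG}. It is defined only for
Schwartz functions of mean zero. The key observation is that the linking number with
coefficients in $(r-1)$-forms on $\B$ is defined for every Schwartz function. On
closed forms it equals the mean times the class given by the de Rham resolution. At
$s=1$ the form that occurs is closed, and is a sum of products of logarithmic
differentials. Their primitives produce the operators $\partial_\ell$.

The use of an open orbit to choose test data follows Loeffler \cite{Loe} and Liu--Sun
\cite{LiuSun}. The translation argument at infinity follows Li--Liu--Sun \cite{LLS}.
At split places, the local identity of Section~\ref{s:local} is due to
Li--Liu--Su--Sun \cite{LLSS}; we give a proof valid at every place. The commutative
algebra in Theorem~\ref{leo} is that of \cite{HT}.

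Section~\ref{s:local} treats the local integrals, and Section~\ref{s:test} the
archimedean test vectors and the periods. Section~\ref{s:ord} defines the regulator.
Section~\ref{s:main} deduces the three results above from
Proposition~\ref{input} on linking numbers, which is proved in Section~\ref{s:link}.

\section{Asai $L$-functions and Flicker zeta integrals}\label{s:local}

\subsection{Flicker zeta integrals}
Fix a place $v$ of $F$, and put $G_n=\GL_n(E_v)$ and $H_n=\GL_n(F_v)$. For
$f\in I(\chi)$ let $W_f(g)=\int_{N(E_v)}f(ug)\psi_E^{-1}(u)\,du$, continued
holomorphically in $\chi$. We view elements of
$\mathcal I(\chi)=I(\chi)\widehat\otimes\mathcal S(F_v^n)$ as functions
$\varphi(g,y)$. For a character $\nu$ of $F_v^\times$, put
\[
Z(\nu,\varphi)=\int_{N(F_v)\backslash H_n}W_{\varphi(\cdot,e_nh)}(h)\,\nu(\det h)\,dh.
\]
When $\Re\nu$ is large, this converges and is continuous in $\varphi$, by the usual
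estimates for Whittaker functions \cite{BP}. The same formula defines $Z$ on
$\mathcal W(\Pi_v)\otimes\mathcal S(F_v^n)$. For finite $v$, the integrals with
$\nu=\nu_0|\cdot|^s$ span $L(s,\Pi_v,\As\otimes\nu_0)\C[q_v^{\pm s}]$
\cite{JPSS,Mat,Hen}.

For $\phi\in\Pi$, $\Phi\in\mathcal S(\A_F^n)$ and a finite order Hecke character
$\nu_0$, the global integral is
\begin{equation}\label{global}
\int_{H(\Q)\backslash H(\A)}\phi(h)\sum_{y\in V\setminus0}\Phi(yh)\,
\nu_0(\det h)|\det h|^s\,dh .
\end{equation}
For $\Re s$ large it is the product of the local integrals \cite{Fli}. Poisson
summation continues it meromorphically, and shows that it converges for all $s$ if
$\Phi(0)=\int\Phi=0$. In general it has at most a simple pole at $s=1$, with residue a
universal constant times
\begin{equation}\label{FR}
\int_{\A_F^n}\Phi\cdot\int_{\R_+H(\Q)\backslash H(\A)}\phi(h)\nu_0(\det h)\,dh.
\end{equation}

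\subsection{The open orbit}
The group $H_n$ acts on $\mathcal X_n=(\bar B\backslash G_n)\times F_v^n$. Write
$u(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ for a column $x$. We
define $z_m\in\GL_m(E)$ recursively, starting from $z_1=1$. Let $\mathcal A_m$ be the
algebra of $a\in M_m(F)$ such that $z_maz_m^{-1}$ is lower triangular. Let $y_m$ be the
column over $F$ with $e_may_m=\tr a$ for all $a\in\mathcal A_m$. Put
$z_{m+1}=\diag(z_m,1)u(\vartheta y_m)$. Then
\begin{equation}\label{zrec}
z_{m+1}u(x)\diag(h,1)=\diag(z_mh,1)\,u\bigl(h^{-1}(x+\vartheta y_m)\bigr).
\end{equation}

\begin{lem}\label{orbit}
\begin{enumerate}[\rm(1)]
\item The point $(\bar Bz_m,e_m)$ has trivial stabilizer and open orbit. The diagonal
entries of $z_maz_m^{-1}$ identify $\mathcal A_m$ with
$\{(a_i)\in E^m:\bar a_i=a_{m+1-i}\}$. The maps $a\mapsto e_ma$ and $a\mapsto ay_m$ are
injective on $\mathcal A_m$. In particular the recursion is well defined.
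\item Let $\Re\nu$ avoid a countable set depending on $\chi$. Consider a distribution
on an $H_n$-stable open subset of $\mathcal X_n$, with test sections in
$\mathcal I(\chi)$, which transforms by $\nu^{-1}\circ\det$. If it vanishes on the
open orbit, it is zero.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We use induction. By \eqref{zrec}, an element $u(x)\diag(h,1)$ fixing
$\bar Bz_{m+1}$ has $h\in\mathcal A_m^\times$, $x=0$ and $hy_m=y_m$. Hence it is the
identity. This holds over any extension of $F$, so the orbit is Zariski open by
dimension. The flag $\bar Bz_{m+1}$ is therefore opposite to its conjugate, which gives
the description of $\mathcal A_{m+1}$. Triviality of the stabilizer gives the first
injectivity, and nondegeneracy of the trace form gives the second.

(2) Take a point of $\mathcal X_n$, with vector $y$, and let
$\mathcal A\subset M_n(F_v)$ be the algebra preserving its flag. Over $\bar F_v$ this is
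an intersection of two Borel subalgebras. So $\mathcal A/\mathfrak r$ is \'etale of
dimension $n$, where $\mathfrak r$ is the radical, and $F_v^n$ has finitely many
geometric submodules. Two generators of a submodule differ by a unit. There are thus
finitely many geometric orbits, and hence finitely many orbits.

If $\mathcal A/\mathfrak r\to y\mathcal A/y\mathfrak r$ is injective, then
$y\mathcal A=F_v^n$ and $\mathfrak r=0$, and the orbit is the open one. Otherwise $y$ is
killed by a non-nilpotent element of $\mathcal A$, hence by an idempotent $e\ne0$. The
stabilizer then contains the elements $1-e+te$, of determinant
$t^{\operatorname{rk}e}$. By Bruhat theory, an equivariant distribution supported on
this orbit forces $|\nu(t)|^{\operatorname{rk}e}$ to belong to a countable set of
characters, determined by $\chi$, the modulus and the symmetric powers of the normal
space.
\end{proof}

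\subsection{Evaluation on the open orbit}
Put $z=z_n$, and define
\begin{gather}
J(\nu,\varphi)=\int_{H_n}\varphi(zh,e_nh)\,\nu(\det h)\,dh,\notag\\
\gamma^+(\nu,\chi)=\prod_{\substack{i<j\\ i+j\le n}}
\gamma\bigl(\chi_i\chi_j^c\cdot\nu\circ\Nm,\ \psi\circ\operatorname{Tr}\bigr)
\prod_{2i\le n}\gamma\bigl(\chi_i|_{F_v^\times}\nu,\ \psi\bigr),\label{gplus}
\end{gather}
where $\chi_j^c(x)=\chi_j(\bar x)$.

\begin{prop}\label{openorbit}
There is $c_v>0$, independent of $\chi$ and $\nu$ and algebraic for finite $v$, such
that $J(\nu,\varphi)=c_v\gamma^+(\nu,\chi)Z(\nu,\varphi)$ whenever $\Re\nu$ is large and
$\varphi$ has compact support in the open orbit.
\end{prop}

\begin{proof}
For $n=1$ we have $J=Z$. Assume the result in rank $m=n-1$, and put
$\chi'=(\chi_1,\dots,\chi_m)$. If $\varphi'\in\mathcal I(\chi')$ is supported over a
compact subset of $\bar B\backslash\bar Bz_mH_m$, then $J(\nu,\varphi')$ is a compact
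integral of Tate integrals for $\mathcal A=\mathcal A_m\otimes F_v$. It converges for
$\Re\nu$ large. By Lemma~\ref{orbit}(2) and density, the identity in rank $m$ extends to
all such $\varphi'$.

In rank $n$, integrate first over the stabilizer of $e_n$. It then suffices to compare
\begin{align*}
Z^0&=\int_{N(F_v)\backslash H_m}W_f(\diag(h,1))\,\nu(\det h)|\det h|^{-1}dh,\\
J^0&=\int_{H_m}\int_{F_v^m}f\bigl(zu(x)\diag(h,1)\bigr)\,\nu(\det h)|\det h|^{-1}dx\,dh,
\end{align*}
for $f\in I(\chi)$ compactly supported in the orbit of $\bar Bz$ under that stabilizer.
For a column $y$ and a row $\xi$, put
\[
\phi(g,y)=|\det g|_{E_v}^{1/2}\int_{F_v^m}f\bigl(\diag(g,1)u(x+\vartheta y)\bigr)dx,
\qquad \hat\phi(g,\xi)=\int\phi(g,y)\psi(-\xi y)\,dy.
\]
Then $\hat\phi\in\mathcal I(\chi')$ has support as in the first paragraph. Integrating
first over the last column in the Jacquet integral gives
$W_f(\diag(h,1))=|\det h|\,W_{\hat\phi(\cdot,e_mh)}(h)$. This holds in the chamber of
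convergence, and hence for all $\chi$. So $Z^0=Z(\nu,\hat\phi)$.

Below, $\doteq$ means equality up to a positive constant independent of $\chi$ and $\nu$.
For finite $v$ these constants are algebraic, being products of volumes and half-integral
powers of $q_v$. By \eqref{zrec},
\[
J^0\doteq\int_{H_m}\phi(z_mh,h^{-1}y_m)\,\nu(\det h)|\det h|^{-1}dh.
\]
For $a\in\mathcal A$, put $\Psi_h(a)=\phi(z_mh,h^{-1}ay_m)$ and
$\theta(a)=\nu(\det a)\prod_i\chi_i(a_i)$. The modulus $\delta_{\bar B}$ is trivial on
$z_m\mathcal A^\times z_m^{-1}$. The choice of $y_m$ gives
$\hat\phi(z_mh,e_mah)\doteq|\det h|^{-1}\hat\Psi_h(a)$, where $\hat\Psi_h$ is the
Fourier transform for $\psi^{-1}\circ\tr$. Thus $J^0$ and $J(\nu,\hat\phi)$ are, up to
such constants, the integrals over $\mathcal A^\times\backslash H_m$ of
$\nu(\det h)|\det h|^{-1}$ times, respectively,
\[
\int_{\mathcal A^\times}\Psi_h(a)\theta^{-1}(a)|\det a|\,d^\times a
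\qquad\text{and}\qquad
\int_{\mathcal A^\times}\hat\Psi_h(a)\theta(a)\,d^\times a .
\]
Tate's functional equation gives $J^0\doteq\gamma(\theta,\psi\circ\tr)J(\nu,\hat\phi)$.
By Lemma~\ref{orbit}(1), this gamma factor is the part of \eqref{gplus} with $i+j=n$ or
$2i=n$. The induction hypothesis supplies the rest.
\end{proof}

\section{Cohomological test vectors and periods}\label{s:test}

\subsection{Invariant functions}
For $g\in G(\C)$ and $\sigma\in\Sigma$, let $g_i$ and $g_i'$ be the rows of the components
of $g$ at $\sigma$ and $\bar\sigma$. For $y\in V\otimes\C$, put
\[
\Delta_{\sigma,i}=\det(g_1,\dots,g_i,g'_1,\dots,g'_{n-i}),\qquad
\nabla_{\sigma,i}=\det(g_1,\dots,g_{i-1},y_\sigma,g'_1,\dots,g'_{n-i}).
\]
They are multiplied by $\sigma(\det h)$ under $h\in H$, so they do not vanish on the open
orbit. The quotients
\[
u_{\sigma,i}=\Delta_{\sigma,i}/\Delta_{\sigma,i-1},\qquad
w_{\sigma,i}=\nabla_{\sigma,i}/\Delta_{\sigma,i}\qquad(1\le i\le n)
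\]
are $H$-invariant, of weights $\sigma(t_i)/\bar\sigma(t_{n+1-i})$ and $\sigma(t_i)^{-1}$.
Let $\mathcal P$ and $\mathcal R$ be the multiples of
\[
\prod_{\sigma,i}u_{\sigma,i}^{\lambda_{\sigma,i}}\qquad\text{and}\qquad
\prod_\sigma\Bigl(\Delta_{\sigma,n}\prod_iw_{\sigma,i}\Bigr)
\]
with value $1$ at $(z,e_n)$. Then $\mathcal P\in\mathcal V_\lambda$ is $H$-invariant. The
function $\mathcal R$ has weight zero, has degree $r$ in $y$, and satisfies
$\mathcal R(gh,yh)=\Nm(\det h)\mathcal R(g,y)$. The product $\mathcal P\mathcal R^t$ is
regular on $G\times V$ for $0\le t\le t_0$.

Enumerate the $w_{\sigma,i}$ as $w_1,\dots,w_r$, in the same order as the $\ell_k$. For
fixed $g$ opposite to its conjugate, they are linear coordinates in $y$. Fix an orientation
of $V\otimes\R$, and let $dy$ be the positive volume form giving $O_F^n$ covolume one. With
differentials taken in $y$,
\begin{equation}\label{dlog}
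\mathcal R^{-1}dy=C_1\,d\log w_1\wedge\dots\wedge d\log w_r
\end{equation}
for a universal $C_1\in\Qbar$, because both sides are $H$-invariant of weight zero.

\subsection{Test vectors in weight zero}
In this subsection and the next we work at one place $\sigma$. Put
\[
\chi_{\lambda,i}(x)=x^{\lambda_{\sigma,i}}\bar x^{\lambda_{\bar\sigma,i}}
|x|_\C^{(n+1-2i)/2}.
\]
The representation $I(\chi_\lambda)$ has a unique irreducible quotient $\pi_\lambda$. It is
the generic cohomological representation $\Pi_\sigma$, and $f\mapsto W_f$ factors through it
\cite[\S2]{LLS}. Let $\tau$ be the minimal $U(n)$-type of $\pi_0$, of highest weight $2\rho$.
We use the following case of the main theorem of \cite{LS}, in which $\lambda=0$ and the
determinant twist has been moved to $\nu$.

\begin{thm}[Lin--She]\label{LinShe}
Let $\epsilon\in\{0,1\}$. The $O(n)$-module $\tau\otimes\det^{n+1+\epsilon}$ contains the
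harmonic polynomials of degree $n\epsilon$ exactly once, and contains none of smaller
degree. There are a vector in this component, and a harmonic polynomial of degree
$n\epsilon$ times a Gaussian, whose Flicker integral for
$\nu=\sgn^{n+1+\epsilon}|\cdot|^s$ is
$L_\epsilon(s)=\Gamma_\R(s+\epsilon)^n\prod_{i<j}\Gamma_\C(s+j-i)$.
\end{thm}

Rescaling the Gaussian or the additive character multiplies this integral by $Cc^s$, with
$C\ne0$ and $c>0$.

The complexified tangent spaces of $\GL_n(\C)/U(n)$ and $\GL_n(\R)/O(n)$ are
$\mathfrak p=M_n(\C)$ and the symmetric matrices $\Sym_n$. The type $\tau$ occurs once in
$\bigwedge^{\binom n2}\mathfrak p$ and once in $\bigwedge^{\binom{n+1}2}\mathfrak p$. Let
$\omega_\sigma^\bt$ and $\omega_\sigma^\tp$ be the projections onto $\tau\subset\pi_0$. They
are the extreme cocycles of $\pi_0$ \cite{BW}. Their coordinates are spanned by the
determinant forms on $\mathfrak p/\mathfrak b$ and on $\mathfrak p/\mathfrak n$
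respectively, where $\mathfrak b$ runs over Borel subalgebras and $\mathfrak n$ over their
nilradicals.

Let $\varphi_{\rm MQ}$ be the Mathai--Quillen Thom form \cite{MQ,BCG} on
$\GL_n(\R)^+/SO(n)\times\R^n$. It is closed and invariant, has degree $n$, and restricts to
a Gaussian of mass one on each fibre. Its pullback along the constant section $y$ is, at
the base point,
\[
\varphi_{\rm MQ}(y)(X_1,\dots,X_n)
=e^{-\pi|y|^2}\bigl(\det(yX_1,\dots,yX_n)+\text{terms of degree}<n\text{ in }y\bigr),
\]
for $X_i\in\Sym_n$. It transforms by $\det$ under $O(n)$. Let $\mathbf v$ span
$\bigwedge^{\rm top}\Sym_n$, and define two elements of $\tau\otimes\mathcal S(\R^n)$ by
\[
\xi^\bt(y)=\bigl(\omega_\sigma^\bt\wedge\varphi_{\rm MQ}(y)\bigr)(\mathbf v),\qquad
\xi^\tp(y)=e^{-\pi|y|^2}\omega_\sigma^\tp(\mathbf v).
\]

\begin{lem}\label{weightzero}
The integrals $Z(\sgn^n|\cdot|^s,\xi^\bt)$ and $Z(\sgn^{n-1}|\cdot|^s,\xi^\tp)$ equal
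$L_1(s)$ and $L_0(s)$, up to nonzero factors $Cc^s$. They vanish for the opposite sign
characters. Moreover $\int\xi^\bt(y)\,dy=0$.
\end{lem}

\begin{proof}
Since $O(n)$ acts on $\mathbf v$ by $\det^{n+1}$, it acts on $\xi^\bt$ and $\xi^\tp$ by
$\det^n$ and $\det^{n+1}$. This gives the vanishing. By Theorem~\ref{LinShe}, the elements
with this equivariance which are a Gaussian times a polynomial of degree at most
$n\epsilon$ form a line, and the polynomial is harmonic of degree $n\epsilon$. Up to
rescaling, the line contains the $O(n)$-average of the test data of that theorem. It
remains to show that our two elements are nonzero.

A triangular nilpotent symmetric matrix is zero. So $\Sym_n\cap\mathfrak n=0$ for the
standard $\mathfrak n$, and $\xi^\tp\ne0$. At $y=e_n$, the leading term of
$\varphi_{\rm MQ}(y)$ is the wedge of the entries of the last row. Hence the leading term of
$\xi^\bt(e_n)$ is a nonzero multiple of $\omega_\sigma^\bt(\bigwedge^{\rm top}\Sym_{n-1})$.
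Take a real orthonormal basis with no member orthogonal to $e_n$, and let $\mathfrak b$
stabilize its flag. A symmetric matrix in $\mathfrak b$ is diagonal in this basis. If it
kills $e_n$, it is zero. Thus $\Sym_{n-1}\cap\mathfrak b=0$, and $\xi^\bt\ne0$.
\end{proof}

\subsection{Translation}
Multiplication of functions gives a map $I(\chi_0)\otimes\mathcal V_\lambda\to I(\chi_\lambda)$.
It descends to $\pi_0\otimes\mathcal V_\lambda\to\pi_\lambda$. Indeed, the kernel of
$I(\chi_0)\to\pi_0$ has smaller Gelfand--Kirillov dimension than $\pi_\lambda$, and so does
its tensor product with $\mathcal V_\lambda$. Below, $\mathcal P\mathcal R^t$ means its
factor at $\sigma$, with value $1$ at $(z,e_n)$.

\begin{lem}\label{translation}
Put $\mathsf g(s)=(2\pi\mathrm i)^{-s}\Gamma(s)$. For $\varphi\in\mathcal I(\chi_0)$,
$0\le t\le t_0$ and $\nu=\sgn^e|\cdot|^s$ with $\Re s$ large,
\[
Z(\nu x^{-t},\mathcal P\mathcal R^t\varphi)
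=\prod_{i<j}\frac{\mathsf g(s-t+b_{\sigma,ij})}{\mathsf g(s+j-i)}\cdot Z(\nu,\varphi).
\]
\end{lem}

\begin{proof}
On the open orbit, $J(\nu x^{-t},\mathcal P\mathcal R^t\varphi)=J(\nu,\varphi)$. By
Proposition~\ref{openorbit} and Lemma~\ref{orbit}(2), the two zeta integrals are
proportional, with ratio $\gamma^+(\nu,\chi_0)/\gamma^+(\nu x^{-t},\chi_\lambda)$.

Suppose that a character $\theta$ of $\R^\times$ or $\C^\times$ satisfies
$x\partial_x\theta=\beta\theta$. Integration by parts in Tate's functional equation gives
$\gamma(x\theta)^{-1}=\frac\beta{2\pi\mathrm i}\gamma(\theta)^{-1}$, and likewise for
$\bar x$. This is the recursion satisfied by $\mathsf g(\beta)$. The exponents $\beta$ in
$\gamma^+(\nu x^{-t},\chi_\lambda)$ are the numbers $s-t+b_{\sigma,i,n+1-j}$, for the
ordered pairs $(i,j)$ with $i+j\le n$. The formula follows.
\end{proof}

\subsection{Periods}\label{ss:periods}
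Let $K_\infty=U(n)^d$ and $Y_K=G(\Q)\backslash G(\A)/K_\infty\R_+K$. The generalized
eigenspace of $\Pi$ for the unramified Hecke operators on $H_c^j(Y_K,M)$ is
\begin{equation}\label{cusp}
H^j(\mathfrak g,K_\infty\R_+;\Pi_\infty\otimes M)\otimes\Pi_f^K .
\end{equation}
It is defined over $\Qbar$ and is represented by rapidly decreasing cusp forms. The first
factor has dimension $\binom{r-1}{j-b}$, and the differentials of the complex computing it
vanish. See \cite{Clo,Fra,Bor,BW}.

Put $\omega_0^\bt=\bigwedge_\sigma\omega_\sigma^\bt$, and define $\omega_0^\tp$ relative to
$K_\infty\R_+$ by $\omega_0^\tp\wedge d\log|\Nm\det|=\bigwedge_\sigma\omega_\sigma^\tp$. We
shall rescale each of them by a universal constant in Section~\ref{s:main}. The maps
$\pi_0\to\pi_\lambda\otimes M$ carry them to cocycles $\omega_\lambda^\bt$ and
$\omega_\lambda^\tp$, which are nonzero by Lemmas~\ref{weightzero} and \ref{translation}.

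The $\Qbar$-valued Whittaker functions form a $\Qbar$-structure on $\Pi_f$. By
\eqref{cusp}, there are $\Omega^\bt,\Omega^\tp\in\C^\times$ such that
\[
[W]^\bt=[\omega_\lambda^\bt\otimes W]/\Omega^\bt,\qquad
[W]^\tp=[\omega_\lambda^\tp\otimes W]/\Omega^\tp
\]
are algebraic classes for all such $W$. We fix a choice of them.

\begin{lem}\label{pole}
The function $\mathcal L(s,1)$ has a simple pole at $s=1$, and the central character of
$\Pi$ is trivial on $\A_F^\times$.
\end{lem}

\begin{proof}
Use \eqref{global} with finite data giving the exact local $L$-factors. First take
$\nu_0=\sgn_{E/F}^n$ and the data $\mathcal P\xi^\bt$ at each real place. The archimedean
integrals are finite and nonzero at $s=1$, and \eqref{FR} vanishes by
Lemma~\ref{weightzero}. So $L^{(p)}(s,\Pi,\As\otimes\sgn_{E/F}^n)$ is regular at $s=1$. Its
product with $L^{(p)}(s,\Pi,\As\otimes\varepsilon)$ is $L^{(p)}(s,\Pi\times\Pi^\vee)$, which
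has a pole by Jacquet--Shalika. Hence $L^{(p)}(s,\Pi,\As\otimes\varepsilon)$ has a pole.
Taking $\nu_0=\varepsilon$ and $\mathcal P\xi^\tp$ shows that the pole is simple and that the
period in \eqref{FR} is not identically zero. Since $\varepsilon^n=1$, the assertion on the
central character follows.

Let $\theta$ be a character $\chi_i\chi_j^c$ or $\chi_i|_{F_v^\times}$ in \eqref{gplus},
restricted to a field factor. By ordinarity, the $p$-adic valuation of $\theta(p)$ is minus
a sum of numbers $b_{\sigma,kl}$ with $k<l$, so it is negative. Therefore no finite order
twist of $\theta$ equals $1$ or $|\cdot|^{-1}$, and $\gamma^+$ is finite and nonzero at $s=1$.
\end{proof}

\section{Ordinary cohomology and the $p$-adic regulator}\label{s:ord}

Let $K_p\subset\GL_n(O_{E,p})$ consist of the matrices that are upper unipotent modulo $p^m$,
for a fixed large $m$. Put
\[
N_0=N(O_{E,p}),\qquad a=\diag(p^{n-1},\dots,p,1),\qquad
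\alpha=(\chi\delta_{\bar B}^{1/2})(a).
\]
Let $f_0\in I(\chi)$ be supported on $\bar BN_0$ and equal to $1$ on $N_0$. If $\mathbf 1_{u,k}$
denotes the indicator function of $\bar BN_0a^{-k}u^{-1}$, with $u\in N_0$, then
\begin{equation}\label{ball}
R(ua^k)f_0=\alpha^k\mathbf 1_{u,k}f_0 .
\end{equation}
So $f_0$ is an eigenvector of $U_p=\lambda(a)[K_paK_p]$, with unit eigenvalue
$\alpha\lambda(a)$. The function $W_{f_0}$ is nonzero, since the Jacquet integral does not
vanish on sections supported in the big cell. It spans the ordinary part of $\Pi_p^{K_p}$,
which is a line \cite[\S5]{Ger}. The character $\chi$ occurs in a Jacquet module of $\Pi_p$,
so it has algebraic values. The same then holds for $W_{f_0}$, because the Jacquet integral
reduces to a finite sum.

For a continuous character $\lambda'$ of $T(\Z_p)$, let $\mathcal C_{\lambda'}$ be the space
of continuous functions of weight $\lambda'$ on $\mathcal U_0=\bar B(O_{E,p})N_0$. Let
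$\mathcal D_{\lambda'}$ be its continuous dual, the space of bounded measures on $N_0$. The
group $K_p$ acts on it, and $a$ acts by pushing forward along $u\mapsto aua^{-1}$. Restriction
to $\mathcal V_\lambda$ gives a map $\mathcal D_\lambda\to M$. By Hida's control theorem
\cite{Hid98}, \cite[\S6]{KT}, it induces Hecke equivariant isomorphisms
\begin{equation}\label{control}
H_c^*(Y_K,\mathcal D_\lambda)^{\rm ord}\simeq H_c^*(Y_K,M)^{\rm ord},\qquad K=K^pK_p.
\end{equation}
For a Whittaker function $W^p$ of $\Pi_f^p$, let $\boldsymbol\omega(W^p)$ be the ordinary lift
of $[W^p\otimes W_{f_0}]^\bt$.

\begin{lem}\label{locconst}
Let $\phi$ be a locally constant function of weight zero on $\mathcal U_0$. At any level
fixing $\phi$, the image of $\phi\cdot\boldsymbol\omega(W^p)$ under $\mathcal D_\lambda\to M$
is $[W^p\otimes W_{\phi f_0}]^\bt$.
\end{lem}

\begin{proof}
We may shrink the level and take $\phi=\mathbf 1_{u,k}$. We have
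$\boldsymbol\omega=(\alpha\lambda(a))^{-k}U_p^k\boldsymbol\omega$. The term of $U_p^k$ indexed
by $u$ takes values in measures on the support of $\mathbf 1_{u,k}$, and the other terms take
values in measures on its complement. So the image is
$\alpha^{-k}R(ua^k)[W^p\otimes W_{f_0}]^\bt$. Now use \eqref{ball}.
\end{proof}

Let $\mathfrak t=\Hom_{\rm cts}(T(\Z_p),L)$, a space of dimension $2r$. For
$\ell\in\mathfrak t$, the character $\lambda(1+\mathsf e\ell)$ over $L[\mathsf e]/(\mathsf e^2)$
gives an exact sequence
\[
0\to\mathcal D_\lambda\to\mathcal D_{\lambda(1+\mathsf e\ell)}\to\mathcal D_\lambda\to0 .
\]
Let $\partial_\ell$ be its connecting map. It commutes with $U_p$ and with $G(\A_f^p)$, so it
acts on \eqref{control}. Choose a continuous function $F_\ell$ on $\mathcal U_0$ with
$F_\ell(\bar bg)=\ell(\bar b)+F_\ell(g)$. Trivializing $\mathcal C_{\lambda(1+\mathsf e\ell)}$ by
$1+\mathsf eF_\ell$ shows that
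\begin{equation}\label{cocycle}
\partial_\ell=\pm\,c_\ell\cup(\cdot),\qquad c_\ell(k)=R(k)F_\ell-F_\ell\in\mathcal C_0,
\end{equation}
where $\mathcal C_0$ is the algebra of functions of weight zero. Hence the $\partial_\ell$ are
linear in $\ell$ and anticommute. By \eqref{cusp} and Schur's lemma, there is an alternating
$(r-1)$-linear form $\rho$ on $\mathfrak t$ such that
\[
\partial_{\ell'_1}\cdots\partial_{\ell'_{r-1}}[W^p\otimes W_{f_0}]^\bt
=\rho(\ell'_1,\dots,\ell'_{r-1})\,[W^p\otimes W_{f_0}]^\tp
\]
for all $W^p$. The regulator \eqref{reg} is $R_p(\Pi)=\rho(\ell_1,\dots,\ell_{r-1})$.

\section{The $p$-adic $L$-function and its residue}\label{s:main}

\subsection{The topological input}
Put $\tilde X=H(\R)^+/SO(n)^d$ and $X=\tilde X/\R_+$, so that $\dim X=b+r-1$. Let
$\B=e_n+p^kO_{F,p}^n$ with $k\ge1$. Let $\mathcal C(\B)$ be the space of continuous $L$-valued
functions on $\B$. Let $\mathcal O$ be the ring of overconvergent analytic functions on $\B$,
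viewed as a polydisc of dimension $r$ over $L$. Its de Rham complex $\Omega^\bullet$ is a
resolution of $L$. Using $dy$, we identify $\Omega^r$ with $\mathcal O$ and $\Omega^{r-1}$ with
vector fields, so that the last differential is $\dv$. Write $\Omega^{r-1}_{\rm cl}$ for its
kernel.

Let $\Gamma\subset H(\Q)^+$ be a torsion-free arithmetic group preserving $\B$. Then
$\Nm\det=1$ on $\Gamma$, and the connecting maps of the resolution give
\[
\cl:H_{r-1}(\Gamma,\Omega^{r-1}_{\rm cl})\longrightarrow H_0(\Gamma,L)=L .
\]
Let $\Phi$ be a $\Gamma$-invariant $\Qbar$-valued Schwartz function on $V\otimes\A_f$, of the
form $\Phi^p\otimes1_\B$. Its \emph{mean} $\mathrm m(\Phi)$ is its integral for the measure
giving $\widehat O_F^{\,n}$ volume one. From now on, $\varphi_{\rm MQ}$ is the product of the
Thom forms at the real places.

\begin{prop}\label{input}
There are linear forms
\[
\lk_\Phi:H_{r-1}(\Gamma,\mathcal C(\B))\to L\quad\text{if }\mathrm m(\Phi)=0,\qquad
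\lkt_\Phi:H_{r-1}(\Gamma,\Omega^{r-1})\to L\quad\text{for all }\Phi.
\]
They are linear in $\Phi$. They are compatible with shrinking $\Gamma$, and with transport by
elements of $H(\Q)^+$ preserving $\B$. They have the following properties.
\begin{enumerate}[\rm(1)]
\item The form $\lk_\Phi$ is bounded on classes with coefficients in $\mathcal C(\B,O_L)$. On
classes with locally polynomial coefficients, it is defined over $\Qbar$ and is given by
integrating the closed form
\begin{equation}\label{eis}
\pm\int_{\R_+}\sum_{y\in V}\Phi(y)\,\mathrm{ev}_y\otimes\varphi_{\rm MQ}(y)
\end{equation}
on $\Gamma\backslash X$. Here $\mathrm{ev}_y$ is evaluation at $y$, and the integral is along
the fibres of $\tilde X\to X$.
\item If $\mathrm m(\Phi)=0$, then $\lkt_\Phi(\zeta)=\lk_\Phi(\dv\zeta)$.
\item If $\zeta\in H_{r-1}(\Gamma,\Omega_{\rm cl}^{r-1})$, then
$\lkt_\Phi(\zeta)=\pm\,\mathrm m(\Phi)\cl(\zeta)$.
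\end{enumerate}
\end{prop}

\subsection{The test data}
Take $k$ large, and put $g_0=z^{-1}a^k$, $f=R(g_0)f_0$ and $\mathcal U=\mathcal U_0g_0^{-1}$. We
transport $\mathcal C_\lambda$, $\mathcal D_\lambda$, $F_\ell$ and $\boldsymbol\omega$ to
$\mathcal U$ by $g_0$. As $k$ grows, $(\bar B\backslash\bar B\mathcal U)\times\B$ shrinks to the
point $(\bar Bz,e_n)$. So we may assume that it is the image of a compact open set
$S\subset\GL_n(O_{F,p})$ under $h\mapsto(\bar Bzh,e_nh)$, and that $f(zh)=\alpha^k$ and
$\varepsilon(\det h)=1$ for $h\in S$. We may also assume that each
$\log\bigl(w_j(g,y)/w_j(g,e_n)\bigr)$ converges on one polydisc larger than $\B$, uniformly for
$g\in\mathcal U$. The function $\mathcal R$ maps $\mathcal U\times\B$ into $\Z_p^\times$.

For $\eta$ of finite order, put $\varphi_\eta=(f\otimes1_\B)\,\eta(\mathcal R)$. Since
$\mathcal R(zh,e_nh)=\Nm\det h$, Proposition~\ref{openorbit} gives
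\begin{equation}\label{Zp}
\prod_{v\mid p}Z(\varepsilon_v\eta_v|\cdot|^s,\varphi_\eta)
=\mathsf v\prod_{v\mid p}\gamma^+(\varepsilon_v\eta_v|\cdot|^s,\chi_v)^{-1},\qquad
\mathsf v=\frac{\alpha^k\vol(S)}{\prod_{v\mid p}c_v}\in\Qbar^\times .
\end{equation}
On the left we mean the zeta integral for the product of the groups at $v\mid p$.

Away from $p\infty$, choose a $\Qbar$-valued finite sum $\xi=\sum W^p\otimes\Phi^p$ whose zeta
integral is $L^{(p)}(s,\Pi,\As\otimes\varepsilon)$. This is possible at each place, because the
integrals of $\Qbar$-valued data span a fractional ideal of $\Qbar[q_v^{\pm s}]$ whose
complexification is generated by the $L$-factor. The same data work for every twist $\eta$. Let
$\varpi$ be a uniformizer at $\mathfrak q\nmid p$. Define $\xi^\varpi$ by replacing each $\Phi^p$ by
$\Phi^p(\varpi^{-1}\,\cdot)$, and put $\xi_{\mathfrak q}=\xi-q^n\xi^\varpi$. The Schwartz functions
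in $\xi_{\mathfrak q}$ have mean zero. By Lemma~\ref{pole}, its zeta integral is
\begin{equation}\label{smooth}
\bigl(1-q^{n-ns}\eta(q)^n\bigr)L^{(p)}(s,\Pi,\As\otimes\varepsilon\eta).
\end{equation}

Let $U=U^pU_p^H\subset H(\A_f)$ be a small compact open subgroup which fixes the data, preserves
$\B$ and satisfies $g_0^{-1}U_p^Hg_0\subset K_p$. By weak approximation,
$H(\Q)^+\backslash H(\A_f)/U$ has representatives $h\in H(\A_f^p)$. For a term
$W^p\otimes\Phi^p$, put
\[
\Gamma_h=H(\Q)^+\cap hUh^{-1},\qquad x_h=|\det h|^{-1}\in\Z_p^\times,\qquad
\Phi_h=\Phi^p(\,\cdot\,h)\otimes1_\B .
\]
The map $\Gamma_h\backslash X\to Y_K$ given by $hg_0$ is proper. Let
$\zeta_h\in H_{r-1}(\Gamma_h,\mathcal D_\lambda)$ be the Poincar\'e dual of the pullback of
$\boldsymbol\omega(W^p)$. A $\Gamma_h$-invariant continuous function $\mathcal F(g,y)$ on
$\mathcal U\times\B$, of weight $\lambda$ in $g$, gives a class
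$\zeta_h\cap\mathcal F\in H_{r-1}(\Gamma_h,\mathcal C(\B))$ by integration in $g$. The same
applies to families of overconvergent forms. We abbreviate
\[
{\sum_h}'(\cdots)=\frac{\vol(U)}{\mathsf v}\sum_h\varepsilon(\det h)\,(\cdots),
\]
and extend all formulas linearly in $W^p\otimes\Phi^p$.

Replacing $h$ by the prime-to-$p$ part of $\gamma h$, with $\gamma\in H(\Q)^+\cap U_p^H$,
multiplies $x_h$ by $\Nm\det\gamma$. Transport by $\gamma$ multiplies $\mathcal R$ by the inverse
of this number. The sums below involve only the product $x_h\mathcal R$. They are therefore
independent of the representatives, and unchanged when $U$ shrinks.

\subsection{Proof of Proposition~\ref{exist}}
For a continuous function $\kappa$ on $\Z_p^\times$, use the data $\xi_{\mathfrak q}$ to define
\begin{equation}\label{measure}
\mu_{\mathfrak q}(\kappa)={\sum_h}'\lk_{\Phi_h}\bigl(\zeta_h\cap\mathcal P\,\kappa(x_h\mathcal R)\bigr).
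\end{equation}
This is a bounded measure, by Proposition~\ref{input}(1).

Take $\kappa=\eta x^t$ with $0\le t\le t_0$. Then $\mathcal P\kappa(\mathcal R)$ is the polynomial
$\mathcal P\mathcal R^t$ times a locally constant function. Write the latter as a sum of products
of functions of $g$ and of $y$, and shrink $U$ to fix them. By Lemma~\ref{locconst},
\eqref{measure} becomes a pairing between algebraic classes $[W]^\bt$ and the forms \eqref{eis}.
In particular its value is algebraic.

The cusp form decreases rapidly, and \eqref{eis} has moderate growth. So the pairing is the
integral of their wedge product \cite{Bor}. Combine the integral over $\Gamma_h\backslash X$ with
the integral over $\R_+$ and the sum over $h$. The result is a universal constant times
$(\mathsf v\,\Omega^\bt)^{-1}$ times the value of \eqref{global} at $s=-t$, for
$\nu_0=\varepsilon\eta$. The local data are $\xi_{\mathfrak q}$ away from $p\infty$,
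$\varphi_\eta$ at $p$, and $\mathcal P\mathcal R^t\xi^\bt$ at each real place.

At a real place we have $\varepsilon\eta|\cdot|^{-t}=\sgn^{n-1+t}\eta\cdot x^{-t}$. By
Lemmas~\ref{weightzero} and \ref{translation}, the integral vanishes unless $\eta(-1)(-1)^t=-1$.
In that case the archimedean part is holomorphic at $s=-t$, and its value is a universal constant
times $\mathcal E_\infty(-t)$. With \eqref{Zp} and \eqref{smooth}, we obtain
\[
\mu_{\mathfrak q}(\kappa)=C_2\bigl(1-q^n\kappa(q)^n\bigr)\mathcal L(-t,\eta)/\Omega^\bt
\]
for a universal $C_2$. We rescale $\omega_0^\bt$ so that $C_2=1$. The factor $1-q^n\kappa(q)^n$ is
nonzero at these points. A bounded measure is determined by its values at characters of finite
order. Hence $\mathcal L_p=\mu_{\mathfrak q}/(1-q^n\kappa(q)^n)$ is independent of $\mathfrak q$
and is unique. \qed

\subsection{The period in the highest degree}
For the unsmoothed data $\xi$, put
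\[
P(\xi)=\mathrm m(\Phi^p\otimes1_\B){\sum_h}'\int_{\Gamma_h\backslash X}
\bigl\langle[W^p\otimes W_f]^\tp,\mathcal P\bigr\rangle\in\Qbar .
\]
Up to a universal constant, $\mathsf v\,\Omega^\tp P(\xi)$ is the expression \eqref{FR} for
$\nu_0=\varepsilon$ and the local data $\xi$, $\varphi_1$ and $\mathcal P\xi^\tp$. Compute the
residue of \eqref{global} from its Euler product, using \eqref{Zp}, Lemma~\ref{weightzero}, and
Lemma~\ref{translation} at $s=1$, $t=0$. This gives
\begin{equation}\label{top}
P(\xi)=C_3\Res_{s=1}\mathcal L(s,1)/\Omega^\tp
\end{equation}
for a universal $C_3$. By Lemma~\ref{pole}, $P(\xi)\ne0$.

Let $\mathfrak t_0\subset\mathfrak t$ be spanned by $\ell_1+\dots+\ell_r$ and the homomorphisms
$\log\sigma(t_i)-\log\bar\sigma(t_{n+1-i})$. It is the tangent space of the essentially conjugate
self-dual weights. It has dimension $r+1$, and $\ell_1,\dots,\ell_{r-1}$ span a complement.

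\begin{lem}\label{rho}
For all $\ell'_1,\dots,\ell'_{r-1}\in\mathfrak t$,
\begin{equation}\label{rhoP}
\mathrm m(\Phi^p\otimes1_\B){\sum_h}'
\bigl\langle\zeta_h,\ \mathcal P\,c_{\ell'_1}\cup\dots\cup c_{\ell'_{r-1}}\bigr\rangle
=\pm\rho(\ell'_1,\dots,\ell'_{r-1})\,P(\xi).
\end{equation}
For $\ell\in\mathfrak t_0$, the class of $c_\ell$ vanishes on each $\Gamma_h$. Hence $\rho$ factors
through $\mathfrak t/\mathfrak t_0$, and $\rho\ne0$ if and only if $R_p(\Pi)\ne0$.
\end{lem}

\begin{proof}
Pairing with $\mathcal P$ factors through $\mathcal D_\lambda\to M$. So \eqref{rhoP} follows from
\eqref{cocycle} and the definition of $\rho$. For the listed generators of $\mathfrak t_0$, we may
take as $F_\ell$ the functions $\sum_{\sigma\in\Sigma}\log\sigma(\det g)$ and $\log u_{\sigma,i}$.
These are $\Gamma_h$-invariant. The rest follows from $P(\xi)\ne0$ and
$\dim\mathfrak t/\mathfrak t_0=r-1$.
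\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Let $\mathbf e$ be the Euler vector field on $V$, and put
$\mathcal F_h=\mathcal P\cdot(x_h\mathcal R)^{-1}$. Since $\mathcal R$ has degree $r=\dim_\Q V$ in $y$,
\begin{equation}\label{div}
\dv(\mathcal F_h\mathbf e)=0,\qquad
\dv\bigl(\log(x_h\mathcal R)\,\mathcal F_h\mathbf e\bigr)=r\,\mathcal F_h .
\end{equation}
Both vector fields are $\Gamma_h$-invariant and overconvergent. For arbitrary tame data $\xi'$, put
\[
A(\xi')={\sum_h}'\lkt_{\Phi_h}(\zeta_h\cap\mathcal F_h\mathbf e),\qquad
A'(\xi')={\sum_h}'\lkt_{\Phi_h}\bigl(\zeta_h\cap\log(x_h\mathcal R)\,\mathcal F_h\mathbf e\bigr).
\]

\emph{Step 1: removing the smoothing.} By \eqref{div} and Proposition~\ref{input}(2),
\[
A'(\xi_{\mathfrak q})=r\,\mu_{\mathfrak q}(x^{-1}).
\]
In $A'(\xi^\varpi)$, substitute $h\varpi$ for $h$. The Schwartz function becomes the function
$\Phi_h$ belonging to $\xi$. We have $\zeta_{h\varpi}=\zeta_h$ by Lemma~\ref{pole} and
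\eqref{control}. Also $\varepsilon(\varpi^n)=1$ and $x_{h\varpi}=q^nx_h$. Therefore
\[
A'(\xi^\varpi)=q^{-n}\bigl(A'(\xi)+n\log q\cdot A(\xi)\bigr),\qquad\text{so}\qquad
A'(\xi_{\mathfrak q})=-n\log q\cdot A(\xi).
\]
At $\kappa=x^{-1}\langle x\rangle^{1-s}$, the smoothing factor is $1-\langle q\rangle^{n(1-s)}$. It
has a simple zero at $s=1$, with derivative $n\log q\ne0$. Thus
\begin{equation}\label{step1}
\lim_{s\to1}(s-1)L_p(s)=-A(\xi)/r .
\end{equation}

\emph{Step 2: passing to the de Rham class.} By \eqref{dlog}, the vector field
$\mathcal F_h\mathbf e$ corresponds to the closed form $x_h^{-1}C_1\mathcal P\beta$, where
\[
\beta=\sum_{j=1}^r(-1)^{j-1}\bigwedge_{i\ne j}d\log w_i .
\]
We have $\mathrm m(\Phi_h)=x_h\,\mathrm m(\Phi^p\otimes1_\B)$. So Proposition~\ref{input}(3) gives
\begin{equation}\label{step2}
A(\xi)=\pm C_1\,\mathrm m(\Phi^p\otimes1_\B){\sum_h}'\cl(\zeta_h\cap\mathcal P\beta).
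\end{equation}

\emph{Step 3: the class of $\beta$.} Let $\mathcal C_0(\Omega^\bullet)$ be the differential graded
algebra of continuous families of forms, indexed by $\bar B\backslash\bar B\mathcal U$ and converging
on a common polydisc larger than $\B$. The function $\log w_i$ is $\Gamma_h$-invariant, and changes
by $-\ell_i(\bar b)$ under $g\mapsto\bar bg$. Hence $\log w_i+F_{\ell_i}$ belongs to
$\mathcal C_0(\Omega^0)$. Its de Rham differential is $d\log w_i$, and its group coboundary is
$c_{\ell_i}$. It follows that
\[
[d\log w_i]=\pm[c_{\ell_i}]\quad\text{in }\mathbb H^1\bigl(\Gamma_h,\mathcal C_0(\Omega^\bullet)\bigr),
\]
with a sign independent of $i$. Hypercohomology is a graded commutative ring, and
$\sum_i[c_{\ell_i}]=0$ by Lemma~\ref{rho}. So the $r$ terms of $\beta$ all have the same class, and
\[
[\beta]=\pm r\,[c_{\ell_1}\cup\dots\cup c_{\ell_{r-1}}].
\]
Up to sign, $\cl$ is the natural map
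$H_{r-1}(\Gamma_h,\Omega^{r-1}_{\rm cl})\to\mathbb H_0(\Gamma_h,\Omega^\bullet)=L$. Thus
$\cl(\zeta_h\cap\mathcal P\beta)$ depends only on $[\beta]$, and equals
$\pm r\langle\zeta_h,\mathcal P\,c_{\ell_1}\cup\dots\cup c_{\ell_{r-1}}\rangle$.

Combining this with \eqref{step1}, \eqref{step2} and \eqref{rhoP}, we obtain
\[
\lim_{s\to1}(s-1)L_p(s)=\pm C_1\,R_p(\Pi)\,P(\xi).
\]
Rescaling $\omega_0^\tp$ multiplies $C_3$ and $\Omega^\tp$ by the same number, and changes neither
$[W]^\tp$ nor $R_p(\Pi)$. We normalize it by $\pm C_1C_3=1$. By \eqref{top}, the nonzero algebraic
number $\pm C_1P(\xi)$ is then $\Res_{s=1}\mathcal L(s,1)/\Omega^\tp$. \qed

\subsection{Proof of Theorem~\ref{leo}}\label{ss:leo}
The equivalence of (a) and (b) follows from Theorem~\ref{main}. For (c), let $K^p$ be the newform
level of $\Pi$, so that $(\Pi_f^p)^{K^p}$ is a line. Let $\mathsf A$ be the completed local ring of
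weight space at $\lambda$. It is a power series ring over $L$ with tangent space $\mathfrak t$.

Hida theory \cite[\S6]{KT}, \cite{HT} provides a bounded complex $C$ of finite free
$\mathsf A$-modules, with a Hecke action up to homotopy. Its base change to an Artinian quotient of
$\mathsf A$ computes the $\Pi$-part of $H_c^*(Y_K,\mathcal D_{\lambda'})^{\rm ord}$ for the
corresponding weight $\lambda'$. By definition, $\mathbb T_\Pi$ is the $\mathsf A$-algebra generated
by the Hecke operators on $H^*(C)$. We take $C$ minimal. By \eqref{cusp} and \eqref{control}, its rank
in degree $b+j$ is $\binom{r-1}j$. The derivative of its differential in the direction $\ell$ is
$\pm\partial_\ell$.

Assume (b). The $2^{r-1}$ classes obtained from $[W]^\bt$ by applying square-free monomials in
$\partial_{\ell_1},\dots,\partial_{\ell_{r-1}}$ are then linearly independent. So they form a basis of
$C\otimes_{\mathsf A}L$. Choose coordinates $X_1,\dots,X_{2r}$ on $\mathsf A$, dual to a basis of
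$\mathfrak t$ beginning with $\ell_1,\dots,\ell_{r-1}$. Put $\mathsf A'=L[[X_r,\dots,X_{2r}]]$. The
linear part of the differential of $C\otimes_{\mathsf A'}L$ is the Koszul differential on
$X_1,\dots,X_{r-1}$. Filtering by powers of the maximal ideal shows that $C\otimes_{\mathsf A'}L$ has
cohomology $L$, in the highest degree only.

Lift a generator to a map $\mathsf A'[-b-r+1]\to C$. Its cone consists of complete flat
$\mathsf A'$-modules and is acyclic modulo the maximal ideal of $\mathsf A'$. Hence the cone is
acyclic. So $H^*(C)$ is free of rank one over $\mathsf A'$, and $\mathbb T_\Pi=\mathsf A'$. This
proves (c).

Assume (c). The support of $H^*(C)$ has codimension $r-1$, which is the length of $C$. By the
acyclicity lemma \cite[Lemma~6.2]{CG}, $C$ is a minimal resolution of its highest cohomology. That
module is cyclic, say $\mathsf A/I$, and so $\mathbb T_\Pi=\mathsf A/I$. By regularity, $I$ is generated
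by $r-1$ members of a regular system of parameters. Thus $C$ is the Koszul complex on these
elements, and $\rho\ne0$. Lemma~\ref{rho} gives (b). \qed

\begin{remark}\label{rem:leo}
Suppose that Leopoldt's conjecture fails for $F$. Then some
$\ell=\sum_{\sigma\in\Sigma}a_\sigma\log\sigma\circ\det$, with the $a_\sigma$ not all equal, has
$c_\ell=0$ on every $\Gamma_h$. Since $\ell\notin\mathfrak t_0$, equation \eqref{rhoP} gives
$R_p(\Pi)=0$. So a pole of $L_p(s)$, for a single $\Pi$, implies Leopoldt's conjecture for $F$ at $p$.
\end{remark}

\section{Linking numbers and the de Rham complex}\label{s:link}
It remains to prove Proposition~\ref{input}.

\subsection{The torus bundle}
Choose a $\Gamma$-stable lattice $\Lambda\subset V$ of periods of $\Phi$, with
$\Lambda\otimes\Z_p=p^kO_{F,p}^n$. The group $\Gamma\ltimes\Lambda$ acts on $\B$ and on
$V_\R=V\otimes\R$. Put
\[
\mathcal T=(\Gamma\ltimes\Lambda)\backslash(X\times V_\R),\qquad
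\mathcal S=(\Gamma\ltimes\Lambda)\backslash\bigl(X\times(V\cap\operatorname{supp}\Phi)\bigr).
\]
Then $\mathcal T$ is a bundle of oriented $r$-tori over $\Gamma\backslash X$. The submanifold
$\mathcal S$ has codimension $r$. It misses the zero section, because $0\notin\B$.

\begin{lem}\label{acyclic}
Let $\mathcal M$ be one of the following modules: $\mathcal C(\B,O_L)$, $\mathcal C(\B)$,
$\Omega^j$, or the locally polynomial functions on $\B$ over a field of characteristic zero. Then
$H_i(\mathcal T,\mathcal M)=0$ for $i<r$. The group $H_r(\mathcal T,\mathcal M)$ is generated by the
classes of a fibre with a constant function, or a constant form, as coefficient.
\end{lem}

\begin{proof}
We have $H_i(\Lambda,\mathcal M)=H^{r-i}(\Lambda,\mathcal M)$. By the Hochschild--Serre spectral
sequence, it suffices to show that $H^i(\Lambda,\mathcal M)=0$ for $i>0$ and that the invariants are
the constants. A basis of $\Lambda$ identifies $\B$ with $\Z_p^r$, and the cohomology is computed by
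the Koszul complex of the difference operators $D_1,\dots,D_r$.

For continuous functions and for polynomials, the assertion follows from the Mahler basis, on which
each $D_i$ is a shift. Functions that are polynomial on each class modulo a fixed power of $p$ reduce
to polynomials by Shapiro's lemma, and we pass to the direct limit.

As a $\Lambda$-module, $\Omega^j$ is a sum of copies of $\mathcal O$. On $\mathcal O$ we have
$D_i=\partial_iu_i$, where $\partial_i=\partial/\partial y_i$ and
\[
u_i=\sum_{m\ge0}\frac1{m+1}\frac{\partial_i^m}{m!},\qquad
u_i^{-1}=\sum_{m\ge0}B_m\frac{\partial_i^m}{m!}.
\]
On the polydisc of radius $\varrho>1$, the operator $\partial_i^m/m!$ has norm at most $\varrho^{-m}$.
The Bernoulli numbers $B_m$ are $p$-adically bounded. So both series converge, and the $u_i$ are
commuting automorphisms. The Koszul complex of the $D_i$ is therefore isomorphic to the de Rham
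complex of $\mathcal O$, which resolves $L$.
\end{proof}

\subsection{Definition of the linking forms and proof of (2)}
The Thom isomorphism gives
$H_r(\mathcal T,\mathcal T\setminus\mathcal S;\mathcal M)=H_0(\mathcal S,\mathcal M)$. The right side is
the module of coinvariants of $\bigoplus_{y\in V\cap\operatorname{supp}\Phi}\mathcal M$. When
$\mathcal M$ consists of functions, it carries the linear form
\[
I_\Phi\bigl((f_y)_y\bigr)=\sum_y\Phi(y)f_y(y).
\]
On a fibre with coefficient $1$, its value is
\begin{equation}\label{fibre}
\sum_{y\in V/\Lambda}\Phi(y)=\mathrm m(\Phi)\vol(V_\R/\Lambda).
\end{equation}

Let $\zeta$ be an $(r-1)$-cycle on the zero section. By Lemma~\ref{acyclic}, $\zeta=\partial\mathsf b$
for a chain $\mathsf b$ in $\mathcal T$. Put
\[
\lk_\Phi(\zeta)=I_\Phi(\mathsf b)\quad\text{for functions},\qquad
\lkt_\Phi(\zeta)=I_\Phi(\dv\mathsf b)\quad\text{for vector fields}.
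\]
The chain $\mathsf b$ is unique up to boundaries and fibres with constant coefficients. So the first
definition is unambiguous when $\mathrm m(\Phi)=0$, by \eqref{fibre}. The second is unambiguous for
every $\Phi$, because a constant vector field has divergence zero.

Enlarging $\mathcal S$ does not affect these forms, so they are linear in $\Phi$. Shrinking $\Lambda$ or
$\Gamma$ replaces $\mathcal T$ by a covering, and a bounding chain there pushes forward to one with the
same value of $I_\Phi$. The forms are thus independent of $\Lambda$ and have the stated compatibilities.
They are also natural in the coefficient module. This proves (2), and the boundedness and
algebraicity in (1).

\subsection{Proof of (3)}
Suppose that $\zeta$ has coefficients in $\Omega^{r-1}_{\rm cl}$. Then $d\mathsf b$ is an $r$-cycle of
$\mathcal T$ with coefficients in $\Omega^r$. By Lemma~\ref{acyclic}, its class is
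$c\,[V_\R/\Lambda]\otimes dy$ for some $c\in L$. By \eqref{fibre},
\[
\lkt_\Phi(\zeta)=c\,\mathrm m(\Phi)\vol(V_\R/\Lambda).
\]
The connecting map of $0\to\Omega^{r-1}_{\rm cl}\to\Omega^{r-1}\to\Omega^r\to0$ sends $[d\mathsf b]$ to
$[\zeta]$. Hence $\cl(\zeta)$ is the image of $[d\mathsf b]$ under the composite of all the connecting
maps, $H_r(\mathcal T,\Omega^r)\to H_0(\mathcal T,L)=L$.

We compute this image on the fibre. Write $dy=dy_1\wedge\dots\wedge dy_r$ in linear coordinates. The
function $y_i$ has de Rham differential $dy_i$, and its group coboundary is the homomorphism
$y_i:\Lambda\to L$. So $[dy]=\pm[y_1\cup\dots\cup y_r]$ in $\mathbb H^r(\Lambda,\Omega^\bullet)$. The value
of this class on the fundamental class of $\Lambda$ is $\pm\vol(V_\R/\Lambda)$. Thus
$\cl(\zeta)=\pm c\vol(V_\R/\Lambda)$, and (3) follows.

\subsection{Proof of the formula in (1)}
This is the transgression argument of \cite{BCG}. Assume $\mathrm m(\Phi)=0$. Fix a finite-dimensional
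invariant space of complex locally polynomial functions on $\B$. On $\tilde X\times V_\R$, with
$x\in V_\R$, consider
\[
\Theta=\sum_{y\in V}\Phi(y)\,\mathrm{ev}_y\otimes\varphi_{\rm MQ}(y-x).
\]
Here $\varphi_{\rm MQ}(y-x)$ is the pullback of the Thom form under $x\mapsto y-x$. This form is closed
and $\Gamma\ltimes\Lambda$-equivariant. Write $\tilde X=X\times\R_+$, with coordinate $t$ on $\R_+$.

As $t\to\infty$, the form $\Theta$ decays rapidly away from $\mathcal S$. As $t\to0$, apply Poisson
summation on each small ball of $\B$ where the coefficient functions are polynomial. The constant term
vanishes because $\Phi^p$ has mean zero, and the other terms decay rapidly. Both estimates hold locally
uniformly, with all derivatives. Hence $\mathcal E=\int_{\R_+}\Theta$ is a closed $(r-1)$-form on
$\mathcal T\setminus\mathcal S$. Its restriction to the zero section is \eqref{eis}.

Near $x=y$, the form $\mathcal E$ differs by a smooth form from the integral over $t\ge1$ of the single
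term indexed by $y$. Since $\varphi_{\rm MQ}$ has mass one on a fibre, the integral of $\mathcal E$ over a
small sphere around $y$ tends to $\pm\Phi(y)\mathrm{ev}_y$. Make $\mathsf b$ transverse to $\mathcal S$ and
remove small discs around the intersection points. Stokes' theorem gives
$\int_\zeta\mathcal E=\pm I_\Phi(\mathsf b)$. This completes the proof of Proposition~\ref{input}. \qed

\end{document}
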